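\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cD{\mathcal{D}}
\newcommand\cO{\mathcal{O}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\id{\operatorname{id}}
\newcommand\Prim{\operatorname{Prim}}
\newcommand\halpha{\hat{\alpha}}
\newcommand\hdelta{\hat{\delta}}
\newcommand\tD{\tilde{D}}
\newcommand\tN{\tilde{N}}
\newcommand\inpr[2]{\langle{#1,#2}\rangle}

\begin{document}
\title[Classification of flows on Kirchberg algebras]{Classification of flows on Kirchberg algebras without the Rohlin property}
\author{Claude}
\date{Autonomous unpublished manuscript}

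\begin{abstract}
We classify all flows on unital separable simple nuclear $C^*$-algebras up to tensoring with the trivial flow on $\cO_2$. We also classify the $\cO_\infty$-stable flows on unital Kirchberg algebras, by ideal-related $KK$-theory when a characteristic obstruction vanishes, and by homotopy type otherwise. The obstruction vanishes for every outer flow and for every flow on $\cO_\infty$.
\end{abstract}

\maketitle

\section{Introduction}
A \textit{flow} on a $C^*$-algebra is a point-norm continuous action of $\R$. Two flows are \textit{cocycle conjugate} if one is conjugate to a perturbation $\Ad w_t\circ\beta_t$ of the other by a unitary cocycle $w$. For $\cD=\cO_2,\cO_\infty$, a flow $\alpha$ is \textit{$\cD$-stable} if it is cocycle conjugate to $\alpha\otimes\id_\cD$.

Goldstein and Izumi \cite{GI} proved that a finite group has only one faithful quasi-free action on $\cO_\infty$ up to conjugacy, that every outer action on a unital Kirchberg algebra absorbs it, and that it is asymptotically representable. Their aim was an equivariant Kirchberg--Phillips theory. Gabe and Szab\'o \cite{GS} have since built such a theory for the amenable actions of a locally compact group that absorb a quasi-free model, which are called isometrically shift-absorbing (see also \cite{I}, \cite{PS}). For $\R$ these are exactly the flows with Kishimoto's Rohlin property \cite{K96}, and a Kirchberg algebra carries only one of them up to cocycle conjugacy \cite{Sz1}. So the theory covers a single flow on each algebra. It excludes every flow with a non-simple crossed product, such as a flow with a ground state, and every flow for which some $\alpha_t$, $t\neq0$, is inner.

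The purpose of this paper is to classify flows with no Rohlin or outerness assumption. Let $\alpha$ be a flow on a unital separable simple nuclear $C^*$-algebra $A$. Our first invariant is the space
$$X(\alpha)=\Prim(A\rtimes_\alpha\R),$$
with the action of $\R$ induced by the dual flow. The second is the group
$$\Lambda(\alpha)=\{(p,t)\in\R^2|\;\exists u\in U(A):\ \alpha_t=\Ad u,\ \alpha_s(u)=e^{ips}u\ \ \forall s\in\R\}.$$
We call $\alpha$ \textit{unobstructed} if $p=0$ for all $(p,t)\in\Lambda(\alpha)$, and \textit{obstructed} otherwise.

\begin{theorem}\label{O2}
Let $\alpha$ and $\beta$ be arbitrary flows on unital separable simple nuclear $C^*$-algebras. Then $\alpha\otimes\id_{\cO_2}$ and $\beta\otimes\id_{\cO_2}$ are cocycle conjugate if and only if $\Lambda(\alpha)=\Lambda(\beta)$ and the spaces $X(\alpha)$ and $X(\beta)$ are equivariantly homeomorphic.
\end{theorem}

The range of this invariant is determined in Section \ref{range}. For the next theorem, let $\vartheta_\alpha\in K_1(A\rtimes_\alpha\R)$ be the element that corresponds to $[1_A]$ under Takai duality and Connes' Thom isomorphism \cite{Co} for the dual flow.

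\begin{theorem}\label{Oinf}
Let $\alpha$ and $\beta$ be unobstructed $\cO_\infty$-stable flows on unital Kirchberg algebras $A$ and $A'$. They are cocycle conjugate if and only if there exist an equivariant homeomorphism $X(\alpha)\cong X(\beta)=:X$ and an invertible element of $KK(X;A\rtimes_\alpha\R,A'\rtimes_\beta\R)$ sending $\vartheta_\alpha$ to $\vartheta_\beta$.
\end{theorem}

Outer flows are unobstructed, and so is every flow on $\cO_\infty$ (Proposition \ref{auto}). Obstructed $\cO_\infty$-stable flows are classified by their homotopy type (Theorem \ref{obstructed}); we have not expressed that invariant in $K$-theoretic terms. Some stabilization is unavoidable with invariants of this kind, because tensoring with $\id_{\cO_\infty}$ preserves them but removes all KMS states.

Theorem \ref{Oinf} rests on a counterpart for flows of the representability theorem of \cite{GI}: the \emph{dual} flow of $\alpha\otimes\id_{\cO_\infty}$ has the Rohlin property exactly when $\alpha$ is unobstructed (Theorem \ref{dual}). This makes Szab\'o's theorem for Rohlin flows on non-simple algebras applicable. Our main technical result is Theorem \ref{ideals}, on the ideals of $(A\otimes D)\rtimes\R$ for an arbitrary second flow $D$. A separation argument converts it into norm estimates. For obstructed flows neither the flow nor its dual has the Rohlin property, and we construct the required morphisms from Heisenberg modules.

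The closest earlier work, apart from \cite{GS} and \cite{Sz1}, is that of Houdayer and Marrakchi \cite{HM}. They classify the flows with full Connes spectrum on the hyperfinite II$_1$ factor by the analogue of $\Lambda(\alpha)$. The resonance phenomenon in Lemma \ref{resonance} is their idea, and we include a proof in the form we need. The method of Section \ref{intertwiners} is an equivariant form of arguments that go back to \cite{ADH}.

We write $\K$ for the compact operators on $\ell^2$ and $\otimes$ for the minimal tensor product. A \textit{column} over $A$ is an element of $M_{n,1}(A)$ for some $n$, and $|c|^2=c^*c$.

\section{Preliminaries for flows}
Until the end of Section \ref{secobs}, $A$ and $A'$ are unital separable simple nuclear $C^*$-algebras with flows $\alpha$ and $\beta$. We put $B=A\rtimes_\alpha\R$, $X=X(\alpha)$ and $\Lambda=\Lambda(\alpha)$. The implementing unitaries of a crossed product are denoted by $\lambda_t$, and $\halpha_q(\lambda_t)=e^{iqt}\lambda_t$. We write the action on $X$ additively.

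A \textit{morphism} $(\varphi,w):(A,\alpha)\to(A',\beta)$ consists of a unital homomorphism $\varphi$ and a continuous $\beta$-cocycle $w$ with $\varphi\circ\alpha_t=\Ad w_t\circ\beta_t\circ\varphi$. Composition is given by $(\psi,w')\circ(\varphi,w)=(\psi\circ\varphi,\psi(w)w')$. Two morphisms $(\varphi,w)$ and $(\psi,w')$ into $(A',\beta)$ are \textit{approximately unitarily equivalent} if there are unitaries $c_n\in A'$ with
\begin{equation}\label{aue}
\|\varphi(x)c_n-c_n\psi(x)\|\to0\quad(x\in A),\qquad \sup_{|t|\leq1}\|w_t\beta_t(c_n)-c_nw'_t\|\to0.
\end{equation}

We call an automorphism $\theta$ \textit{topologically free} if the irreducible representations $\pi$ that are not equivalent to $\pi\circ\theta$ form a faithful family. If $\theta$ is topologically free, so is $\theta\otimes\theta'$ for any $\theta'$. We use the following known facts.
\begin{itemize}
\item[(F1)] The ideals of $C\rtimes\R$ that are invariant under the dual flow are the ideals $I\rtimes\R$ with $I\subset C$ invariant \cite{GL}. In particular, $X$ has no nontrivial closed invariant subset.
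\item[(F2)] An automorphism of a separable simple $C^*$-algebra that fixes the class of every irreducible representation is implemented by a unitary multiplier \cite[Theorem 2.1]{K81}.
\item[(F3)] Let a countable abelian group act, possibly with a twist, on a separable $C^*$-algebra $C$, and assume that every nontrivial element is topologically free. Then every nonzero ideal of the crossed product meets $C$ (\cite[Sections 6, 7]{OP} and \cite{PR}).
\item[(F4)] Let $C$ be separable. Every primitive ideal of $C\rtimes\R$ is induced from a primitive ideal $Q$ of $C\rtimes H$, where $H$ is the stabilizer of some $\mathfrak p\in\Prim C$ and $Q$ restricts to $\mathfrak p$ (\cite{GR}, \cite[Theorem 8.21]{W}).
\item[(F5)] If $C$ is separable, then $\Prim(B\otimes C)=X\times\Prim C$, and the quotient at $(x,x')$ is $B/x\otimes C/x'$ \cite[Proposition 2.17]{BK}.
\end{itemize}

A pair $(p,t)$ belongs to $\Lambda$ if and only if there is a unitary $z\in M(B)$ with
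\begin{equation}\label{z}
\Ad z=\halpha_p,\qquad \halpha_q(z)=e^{iqt}z\quad(q\in\R).
\end{equation}
Indeed, given $u$ we take $z=u^*\lambda_t$, and given $z$ the unitary $u=\lambda_tz^*$ lies in $A$ by Landstad's theorem \cite[7.8.8]{Pe}. Hence $X$ and $\Lambda$ are cocycle conjugacy invariants. They do not change under tensoring with $\id_\cD$, since the commutant of $1\otimes\cD$ in $A\otimes\cD$ is $A\otimes1$. As $\alpha_t(u)=u$, we have $pt\in2\pi\Z$ on $\Lambda$.

\begin{lemma}\label{subgroup}
A subgroup $S\subset\R^2$ on which $pt\in2\pi\Z$ is discrete or is contained in a coordinate axis.
\end{lemma}

\begin{proof}
We may assume that $S$ is closed. If it is not discrete, it contains a line through the origin. The function $pt$ vanishes on this line, so it is an axis, say $t=0$. For $(p_0,t_0)\in S$ we get $(p+p_0)t_0\in2\pi\Z$ for all $p$, and so $t_0=0$.
\end{proof}

\begin{lemma}\label{free}
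Let $r\neq0$ fix a point $x\in X$.
\begin{itemize}
\item[(1)] $B/x$ has no nontrivial $\halpha_r$-invariant ideal. If $r$ fixes every point of $X$, then $X\cong\R/H$ for a closed subgroup $H$.
\item[(2)] If $\Lambda$ has no element of the form $(r,t)$, then $\halpha_r$ is topologically free on $B/x$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Let $F=\overline{\{x\}}$, and let $F'\subset F$ be nonempty, closed and $r\Z$-invariant. The set $[0,|r|]+F'$ is closed and invariant, hence equal to $X$. So $F\subset q+F'\subset q+F$ for some $q$. The numbers $q$ with $F\subset q+F$ form a closed subsemigroup of the compact group $\R/r\Z$, hence a subgroup. Thus $F=q+F$ and $F'=F$.

If $r$ fixes every point, this shows that points are closed and that the action is transitive. The orbit map $\R/r\Z\to X$ is then closed, which gives the second claim.

(2) By (1) it suffices to find one irreducible representation of $B/x$ that is moved. Suppose there is none. Then $r$ fixes every point of $F$, and hence of $X=\R+F$. So $X=\R/H$ and $B/x$ is simple, and by (F2) $\halpha_r$ is inner on $B/x$.

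If $H=\R$, an implementing unitary is an eigenvector of $\halpha$, since $M(B)$ has trivial center. By (\ref{z}) this contradicts the assumption. If $H\cong\Z$, then $(B/x)\rtimes H$ is Morita equivalent to the simple algebra $B\rtimes\R$ by Green's theorem \cite[Theorem 17]{Gr}. But a $\Z$-action on a simple algebra with a nonzero inner power has a non-simple crossed product.
\end{proof}

\begin{lemma}\label{obs}
If $\alpha$ is obstructed, then $\Lambda$ is discrete and meets both axes only in $0$, and $B$ is simple. If $\alpha$ is unobstructed and $B$ is prime, then $\Lambda=0$.
\end{lemma}

\begin{proof}
Since $A$ has trivial center, $\Lambda$ meets the axis $t=0$ only in $0$. Let $(p,t)\in\Lambda$ with $p\neq0$. Then $\Lambda$ is discrete by Lemma \ref{subgroup}. If $(0,t')\in\Lambda$ with $t'\neq0$, then $pt,pt'\in2\pi\Z$, so $t/t'$ is rational, and $\Lambda$ contains a nonzero point on the axis $t=0$. This is impossible.

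Since $\halpha_p$ is inner, $X=\R/H$ by Lemma \ref{free}. If $X$ were a circle, the Dauns--Hofmann theorem and (\ref{z}) would give $(0,t')\in\Lambda$ with $t'\neq0$. So $X$ is a point. The last claim holds because a nonzero $(0,t)\in\Lambda$ gives a non-scalar central multiplier of $B$.
\end{proof}

\section{Approximate intertwiners}\label{intertwiners}
This section reduces the construction of approximate intertwiners to a statement about ideals. Let $(\pi,U)$ be a covariant representation of $(A',\beta)$ on $H$, and let $N=\pi(A')'$. We denote by $N_c$ the $C^*$-algebra of elements of $N$ on which $\Ad U$ is norm continuous. A morphism $(\varphi,w):(A,\alpha)\to(A',\beta)$ defines a representation $\rho_\varphi$ of $(A\otimes N_c)\rtimes\R$ by
$$\rho_\varphi(x\otimes d)=\pi(\varphi(x))d,\qquad\rho_\varphi(\lambda_t)=\pi(w_t)U_t.$$

\begin{theorem}\label{HB}
Let $(\varphi,w)$ and $(\psi,w')$ be morphisms such that $\ker\rho_\varphi\subset\ker\rho_\psi$ for every $(\pi,U)$. Then there are contractive columns $c_n$ over $A'$ that satisfy $c_n^*c_n\to1$ and (\ref{aue}).
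\end{theorem}

\begin{proof}
Replacing $\beta$ by $\Ad w'\circ\beta$ and $w$ by $ww'^*$, we may assume $w'=1$. The formula $c^t=w_t\beta_t(c)$ defines an isometric action of $\R$ on columns. Fix a finite set $F\subset A$. For a contractive column $c$, put
$$Q(c)=1-c^*c+\sum_{x\in F}|\varphi(x)c-c\psi(x)|^2+\int_{-2}^2|c^t-c|^2dt\in A'_+.$$
Let $\bar c=\frac12\int_{-1}^1c^sds$. For $|t|\leq1$ the Cauchy--Schwarz inequality gives $\|\bar c^{\,t}-c\|\leq\|Q(c)\|^{1/2}$, and hence $\|c^t-c\|\leq2\|Q(c)\|^{1/2}$. It is therefore enough to prove $\inf_c\|Q(c)\|=0$.

Suppose that the infimum is positive. The elements $Q(c)$ form a convex set, as one sees by stacking $\sqrt\mu\, c$ and $\sqrt{1-\mu}\,c'$. By the Hahn--Banach theorem, there is a state $\omega$ with $\inf_c\omega(Q(c))>0$. We have $\|Q(c^s)-\beta_s(Q(c))\|\to0$ as $s\to0$, uniformly in $c$. So the average of $\omega\circ\beta_s$ over a small interval has the same property.

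This average is normal on the weak closure $M$ of $A'$ in the regular covariant representation induced from $\omega$. Adding a faithful normal state, we get a faithful normal state of $M$ with the same property. Represent $M$ in standard form on $H$, let $U$ be the canonical implementation of $\beta$, and let $\xi$ be the vector of this state in the natural cone. Thus
\begin{equation}\label{sep}
\inf_c\inpr{Q(c)\xi}{\xi}>0,
\end{equation}
and $\xi$ is cyclic for $N=M'$.

By the assumption and Arveson's theorem, there is a unital completely positive (ucp) map $\Psi_0$ of $B(H)$ with $\Psi_0\circ\rho_\varphi=\rho_\psi$ on the crossed product and its multipliers. Let $\Psi$ be a point-weak$^*$ limit point of
$$T\mapsto\Psi_0\Big(\frac1\epsilon\int_0^\epsilon\rho_\varphi(\lambda_t)T\rho_\varphi(\lambda_t)^*dt\Big)$$
as $\epsilon\to0$. Then $\Psi\circ\rho_\varphi=\rho_\psi$ on $A$ and on $C^*(\R)$. Since the averages of elements of $N$ lie in $N_c$, the map $\Psi$ is the identity on all of $N$. In particular it is $N$-bimodular.

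Approximate the state $\inpr{\Psi(\cdot)\xi}{\xi}$ in the weak$^*$ topology by a net of normal states $\omega_i$ of $B(H)$. Passing to convex combinations, we may assume that $\omega_i|_N$ converges in norm to the vector state of $\xi$. Let $\zeta_i\in\ell^2\otimes H$ be a vector representing $\omega_i$, and let $\xi_i$ be the vector in the natural cone representing $\omega_i|_N$. Then $\xi_i\to\xi$ by the Powers--St{\o}rmer inequality \cite{H}. The partial isometry $c_i:y\xi_i\mapsto(1\otimes y)\zeta_i$, $y\in N$, is an infinite column over $M$, and $\|c_i\xi-\zeta_i\|\to0$. Testing on $N\xi$, we get
$$c_i^*(1\otimes T)c_i\to\Psi(T)\quad\text{weakly},\qquad T\in B(H).$$
Expanding the square of the norm, we see that $(1\otimes\rho_\varphi(b))c_i-c_i\rho_\psi(b)\to0$ strongly for $b\in A\cup C^*(\R)$. The set $\{\lambda_tb\}_{|t|\leq2}$ is norm compact for $b\in C^*(\R)$, and $C^*(\R)$ acts nondegenerately. So the convergence also holds for $b=\lambda_t$, uniformly for $|t|\leq2$ and on compact sets of vectors. Finally,
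$$(c^t-c)\xi=\big((1\otimes\rho_\varphi(\lambda_t))c-c\rho_\psi(\lambda_t)\big)U_t^*\xi.$$
By the Kaplansky density theorem, we can replace $c_i$ by finite contractive columns over $A'$. We obtain a contradiction with (\ref{sep}).
\end{proof}

\section{Ideals of crossed products}
Let $\delta$ be a flow on a unital $C^*$-algebra $D$. We put
$$\cB=(A\otimes D)\rtimes_{\alpha\otimes\delta}\R,\qquad\tD=D\rtimes_\delta\R\subset\cB.$$
Let $\Gamma$ be the action of $\R^2$ on $\cB$ that fixes $A$ and satisfies $\Gamma_{(s,q)}(d)=\delta_s(d)$ for $d\in D$ and $\Gamma_{(s,q)}(\lambda_t)=e^{iqt}\lambda_t$.

If $\alpha$ is obstructed, we fix a basis $\Lambda_0$ of $\Lambda$, and a unitary $u_k\in A$ as in the definition of $\Lambda$ for each $k=(p,t)\in\Lambda_0$. In this case we assume that $D$ contains unitaries $y_k$ with
\begin{equation}\label{y}
\delta_t=\Ad y_k,\qquad\delta_s(y_k)=e^{-ips}y_k.
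\end{equation}
Then $z_k=(u_k\otimes y_k)\lambda_t^*$ is central in $M(\cB)$. If $\alpha$ is unobstructed, we put $\Lambda_0=\emptyset$. Let $J_0$ be the ideal generated by $(z_k-1)\cB$, $k\in\Lambda_0$. The elements of $\R^2$ that fix all $z_k$ form the cocompact subgroup
$$\Omega=\{(s,q)|\;sp+qt\in2\pi\Z\text{ for all }(p,t)\in\Lambda_0\}.$$
Our goal in this section is the following theorem.

\begin{theorem}\label{ideals}
\begin{itemize}
\item[(1)] If $\alpha$ is unobstructed, every ideal of $\cB$ is invariant under $\Gamma_{(s,0)}$ for all $s\in\R$.
\item[(2)] If $\alpha$ is obstructed, every representation of $\cB$ that is faithful on $D$ and sends each $z_k$ to $1$ has kernel $J_0$.
\end{itemize}
\end{theorem}

\begin{lemma}\label{compact}
Let $J\supset J_0$ be a $\Gamma_\Omega$-invariant ideal that does not contain $I\rtimes\R$ for any nonzero invariant ideal $I$ of $D$. Then $J=J_0$.
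\end{lemma}

\begin{proof}
The ideals of $A\otimes D$ have the form $A\otimes I$, so (F1) gives $\bigcap_r\Gamma_r(J)=0$. As $\Omega$ is cocompact, the union of the translates of the hull of $J$ is closed, and hence it is $\Prim\cB$. Thus a primitive ideal $P\supset J_0$ has the form $\Gamma_r(P')$ with $P'\supset J$. Each $z_k$ is an eigenvector of $\Gamma$ and equals $1$ modulo both $P$ and $P'$. Hence $r\in\Omega$ and $P\supset J$.
\end{proof}

Let $\delta$ be a flow on a von Neumann algebra $N$, and put $\tN=N\rtimes_\delta\R$ and $Y=N'\cap\tN$. The action $\gamma_{(s,q)}=\Ad\lambda_s\circ\hdelta_q$ of $\R^2$ on $\tN$ preserves $Y$. We identify $(p,t)$ with the character $(s,q)\mapsto e^{i(sp+qt)}$.

\begin{lemma}[cf.\ \cite{HM}]\label{resonance}
Every point $(p_0,t_0)$ in the Arveson spectrum of $\gamma|_Y$ satisfies $p_0t_0\in2\pi\Z$.
\end{lemma}

\begin{proof}
Let $I_1=[p_0-1,p_0+1]$ and $I_2=[-t_0-1,-t_0+1]$. Choose a Schwartz function $h$ with $\iint h(s,q)e^{i(sp+qt)}dsdq=e^{ipt}$ near $I_1\times I_2$. If $y\in Y$ has $\Ad\lambda$-spectrum in $I_1$ and $x\in\tN$ has $\hdelta$-spectrum in $I_2$, then
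$$xy=\iint h(s,q)\,\lambda_sy\lambda_s^*\,\hdelta_q(x)\,dsdq.$$
Indeed, for $x=n\lambda_t$ with $n\in N$ and $t$ near $I_2$, both sides equal $\lambda_ty\lambda_t^*x$. The general case follows by linearity and $\sigma$-weak continuity.

Take $y_j\in Y$ of norm one whose spectra shrink to $(p_0,t_0)$, and apply the formula with $y=y_j$ and $x=y_j^*$. By dominated convergence,
$$\|y_j^*y_j-e^{-ip_0t_0}y_jy_j^*\|\to0.$$
Both $y_j^*y_j$ and $y_jy_j^*$ are positive of norm one, so $e^{ip_0t_0}=1$.
\end{proof}

\begin{proposition}\label{key}
Let $D$ be separable, and let $\rho$ be an irreducible representation of $\cB$ on $H$. Assume that $\rho$ is faithful on $\tD$, that $\rho(D)''=\rho(A)'$, and that $\rho(z_k)=1$ for $k\in\Lambda_0$. If $\alpha$ is unobstructed, assume also that $B$ and $\tD$ are primitive. Then $\ker\rho=J_0$.
\end{proposition}

\begin{proof}
By Lemma \ref{obs}, $B$ is primitive and $\Lambda_0$ generates $\Lambda$ in both cases. Let $N=\rho(A)'$, with the flow $\delta_t=\Ad\rho(\lambda_t)$. Since $A$ is nuclear, $N$ and $\tN$ are injective. So there is a ucp map $\Phi_0:B(H)\to\tN$ with $\Phi_0(\rho(b))=b$ for $b\in M(\tD)$. Put $\Theta=\Phi_0\circ\rho$ and $\Phi=\Theta|_A$. Then $\Phi$ is an equivariant ucp map of $A$ into $Y$, and
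$$\Theta(xb)=\Phi(x)b,\qquad x\in A,\ b\in\tD.$$
The set
$$J_\Phi=\{z\in\cB|\;\Theta(x'zx)=0\text{ for all }x,x'\in A\}$$
is an ideal that contains $\ker\rho$ and meets $\tD$ only in $0$. The map $\gamma_r\circ\Theta\circ\Gamma_r^{-1}$ sends $xb$ to $\gamma_r(\Phi(x))b$. So the ideal $J_{\gamma_r\circ\Phi}$, defined in the same way, equals $\Gamma_r(J_\Phi)$. By Lemma \ref{compact}, it suffices to show that $J_\Phi$ is $\Gamma_\Omega$-invariant.

The fixed point algebra of $\gamma$ in $Y$ is $Z(N)^\delta$, which is trivial because $\rho$ is irreducible. Hence the spectrum $S$ of $\gamma|_Y$ is a closed subgroup \cite[8.8]{Pe}. For $k=(p,t)\in\Lambda_0$, the unitary $\Phi(u_k)=\lambda_ty_k^*$ is an eigenvector with eigenvalue $k$, so $\Lambda\subset S$. By Lemmas \ref{subgroup} and \ref{resonance} there are three cases. The first two occur only if $\Lambda=0$.

\smallskip
\textit{Case 1: $S$ lies in the axis $t=0$.} Then $\hdelta$ is trivial on $Y$, so $J_\Phi$ is invariant under the dual flow. By (F1), $J_\Phi=0$.

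\smallskip
\textit{Case 2: $S$ lies in the axis $p=0$.} Then $Y$ is the center of $\tN$. Extend a faithful irreducible representation $\sigma$ of $\tD$ to a ucp map $E$ on $\tN$. Then $E(Y)\subset\C$, and $\phi=E\circ\Phi$ is an $\alpha$-invariant state with $E(\Theta(xb))=\phi(x)\sigma(b)$. Hence $J_\Phi$ is annihilated by the tensor product of $\sigma$ with the covariant GNS representation of $\phi$. Since $\sigma$ weakly contains the regular representation of $\tD$, this tensor product is faithful on $\cB$. So $J_\Phi=0$.

\smallskip
\textit{Case 3: $S$ is discrete and does not lie in the axis $p=0$.} Now $\gamma$ factors through an ergodic action of the compact group $\hat S$ on $Y$. By \cite{OPT}, $Y$ has an invariant faithful normal trace $\tau$, and $L^2(Y,\tau)$ has an orthonormal basis of unitary eigenvectors $v_k$, $k\in S$. We take $v_k=\Phi(u_k)$ for $k\in\Lambda_0$. Let $\bar v_k$ be right multiplication by $v_k$ on $L^2(Y)$, and let $W$ be the $C^*$-algebra generated by these operators. It is a twisted group algebra of $S$. It carries the flow implemented by the unitaries $V_g:y\mapsto\lambda_gy\lambda_g^*$. Put
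$$\cA=(A\otimes W)\rtimes\R.$$
For $r\in\Omega$, the map $\Psi=\gamma_r\circ\Phi$ still satisfies $\Psi(u_k)=v_k$ for $k\in\Lambda_0$. Let $\kappa_\Psi$ be the representation of $\cA$ on the Stinespring space $A\otimes_\Psi L^2(Y)$ in which $A$ acts on the first factor, $W$ acts on the second, and $\lambda_g$ acts as $\alpha_g\otimes V_g$. We show that $\ker\kappa_\Psi$ does not depend on $r$, and that it determines $J_\Psi$.

The algebra $\cA$ is a twisted crossed product of $B$ by $S$, in which $\bar v_{(p,t)}$ implements $\halpha_{-p}$. Let $S_0=S\cap\{p=0\}$. The following unitaries are central in $M(\cA)$:
$$\bar v_k\quad(k\in S_0),\qquad\zeta_k=(u_k\otimes\bar v_k^*)\lambda_t^*\quad(k=(p,t)\in\Lambda_0).$$
For the second family, note that $v_k\in N\lambda_t$, so that $\Ad v_k=\Ad\lambda_t$ on $Y$. Let $Z$ be the $C^*$-algebra generated by both families. The fiber of $\cA$ at a character of $Z$ is a quotient of a twisted crossed product of $B$ by $S/(S_0+\Lambda)$. By Lemma \ref{free} with $x=0$, this action has no nontrivial invariant ideal, and its nontrivial elements are topologically free. By (F3), each fiber is simple or zero.

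So $\ker\kappa_\Psi$ is determined by the set of characters at which $\kappa_\Psi(\cA)$ has a nonzero fiber. We have $\kappa_\Psi(\zeta_k)=1$, because $\zeta_k$ fixes the cyclic vector $1\otimes1$. Conversely, let $\chi$ be a character of $Z$ with $\chi(\zeta_k)=1$ for all $k\in\Lambda_0$. The closed span of the vectors $1\otimes v_k$, $k\in S_0$, is fixed pointwise by all $\lambda_g$, and $C^*(\bar v_k|\;k\in S_0)$ acts faithfully on it. Hence, if $\int f=1$, then $\|\kappa_\Psi(\lambda(f)z)\|\geq|\chi(z)|$ for all $z\in Z$, and the fiber at $\chi$ is nonzero. This proves that $\ker\kappa_\Psi$ does not depend on $r$.

Let $\mathcal M$ be the set of normal states of $\tN$ of the form $\mu_0\circ\int f(r')\gamma_{r'}dr'$, where $\mu_0$ is a normal state and $f$ is a probability density with compactly supported Fourier transform. It is norm dense in the normal states. Take $\mu\in\mathcal M$, and represent it by a vector $\eta\in L^2(\tN)$. Only finitely many $\mu(v_k)$ are nonzero, so $\mu|_Y$ is dominated by a multiple of $\tau$. Hence $T:L^2(Y)\to L^2(\tN)$, $Ty=y\eta$, is bounded and $Y$-linear.

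For $d\in D$, the operator $T^*d\lambda_gTV_g^*$ commutes with $Y$. It is therefore right multiplication by some $m(d,g)\in Y$, and
\begin{equation}\label{m}
\tau(y\,m(d,g))=\mu(yd\lambda_g),\qquad y\in Y.
\end{equation}
If $d$ has compact $\delta$-spectrum and $g$ stays in a compact set, (\ref{m}) shows that $m(d,g)$ is a combination of a fixed finite set of $v_k$, with continuous coefficients.

Fix a faithful regular covariant representation of $A$ on $H_0$. Then $\cA$ acts faithfully on $H_0\otimes L^2(Y)$, and $\cB$ acts on $H_0\otimes L^2(\tN)$. The previous paragraph shows that the bounded map
$$R_\mu(z)=(1\otimes T)^*z(1\otimes T)$$
sends a dense subspace of $\cB$, and hence all of $\cB$, into $\cA$. It does not involve $\Psi$. Write $\Theta_\Psi=\gamma_r\circ\Theta\circ\Gamma_r^{-1}$. For $x,x'\in A$ and $y,y'\in Y$ we have
$$\inpr{\kappa_\Psi(R_\mu(z))(x\otimes y)}{x'\otimes y'}=\mu\big(y'^*\Theta_\Psi(x'^*zx)y\big).$$
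Indeed, for $z=ad\lambda(f)$ with $a\in A$, $d$ as above and $f\in C_c(\R)$, (\ref{m}) shows that both sides equal
$$\int f(g)\,\tau\big(y'^*\Psi(x'^*a\alpha_g(x))\lambda_gy\lambda_g^*\,m(d,g)\big)\,dg.$$
Consequently, $z\in J_\Psi$ if and only if $R_\mu(z)\in\ker\kappa_\Psi$ for all $\mu\in\mathcal M$. So $J_\Psi=\Gamma_r(J_\Phi)$ does not depend on $r\in\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ideals}]
We show that every ideal containing $J_0$ is invariant under $\Gamma_{(s,0)}$ in case (1), and under $\Gamma_\Omega$ in case (2). This proves (1), and (2) then follows from Lemma \ref{compact}.

By an inductive limit argument we may assume that $D$ is separable. It suffices to treat the kernel of an irreducible representation $\rho$ with $\rho(z_k)=1$. Replace $D$ by a separable invariant weakly dense $C^*$-subalgebra of $\rho(A)'$ that contains $\rho(D)$ and on which $\Ad\rho(\lambda_t)$ is norm continuous. Invariance of the new kernel implies invariance of the old one. So we may assume that $\rho$ is faithful on $D$ and that $\rho(D)''=\rho(A)'$.

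Let $w_s$ implement $\Gamma_{(s,0)}$ in the crossed product of $\cB$ by this flow. Then $A$ and the unitaries $\lambda_tw_t^*$ commute with $D$ and the unitaries $w_s$. So this crossed product is $C=B\otimes\tD$, with dual flow $\halpha_{-q}\otimes\hdelta_q$. By Takai duality, $\cB\otimes\K\cong C\rtimes\R$, and $\Gamma_{(s,0)}$ acts on ideals as the dual flow of $C\rtimes\R$, up to orientation. Let $P$ be the primitive ideal of $C\rtimes\R$ corresponding to $\ker\rho$. An invariant ideal $B\otimes I'$ of $C$ has $I'=I\rtimes\R$ by (F1), and its crossed product corresponds to $(A\otimes I)\rtimes\R$. If it is contained in $P$, then $I=0$.

Suppose that the restriction of $P$ to $C$ is zero. Then $\ker\rho$ contains no nonzero ideal invariant under the flow $\Gamma_{(s,0)}$. Since this flow is inner on $\tD$, the ideal generated by $\tD\cap\ker\rho$ is invariant, and hence $\rho$ is faithful on $\tD$.

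In case (2), $B$ is simple, so every ideal of $C$ has the form $B\otimes I'$. The restriction of $P$ is therefore zero, and Proposition \ref{key} gives $\ker\rho=J_0$.

In case (1), take $\mathfrak p=(x,x')$, $H$ and $Q$ as in (F4) and (F5). If $H=\R$, then $x=0$ by minimality, and $x'=0$ by the observation above. So $B$ and $\tD$ are primitive and $P$ restricts to zero. Proposition \ref{key} gives $\ker\rho=0$.

Otherwise $H$ is discrete. By Lemma \ref{free}, its nonzero elements are topologically free on $B/x$, and hence on $C/\mathfrak p=B/x\otimes\tD/x'$. By (F3), $Q=\mathfrak p\rtimes H$. Induction in stages shows that $P$ is induced from the trivial subgroup, so it is invariant under the dual flow.
\end{proof}

\section{Dual Rohlin property and the classification theorem}
For a flow $\gamma$ on a separable $C^*$-algebra $C$, let $F_\gamma(C)$ be the algebra of $\gamma$-equicontinuous central sequences modulo those that annihilate $C$. The flow has the \textit{Rohlin property} if $F_\gamma(C)$ contains a unitary eigenvector for every real eigenvalue. It is \textit{isometrically shift-absorbing} if there is an equivariant linear map $\mathfrak s:L^2(\R)\to F_\gamma(C)$ with $\mathfrak s(\eta)^*\mathfrak s(\xi)=\inpr{\xi}{\eta}1$. The two properties are equivalent if $C\cong C\otimes\cO_\infty$ \cite[Corollary 6.15]{GS}.

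\begin{theorem}\label{dual}
The dual flow of $\alpha\otimes\id_{\cO_\infty}$ has the Rohlin property if and only if $\alpha$ is unobstructed.
\end{theorem}

\begin{proof}
Put $C=B\otimes\cO_\infty$ and $\gamma=\halpha\otimes\id$. If $\alpha$ is obstructed, some $\gamma_p$ with $p\neq0$ is inner. It then acts trivially on $F_\gamma(C)$, and the Rohlin property fails.

Assume that $\alpha$ is unobstructed, and let $s\in\R$. We have $\alpha_s\otimes\id_D=\Ad\lambda_s\circ\Gamma_{(-s,0)}$ on $\cB$. By Theorem \ref{ideals}, the morphisms $(\id,1)$ and $(\alpha_s,1)$ satisfy the assumption of Theorem \ref{HB}. We get approximately isometric, approximately invariant columns $c=(c_i)$ with $xc\approx c\alpha_s(x)$ for $x\in A$.

Choose isometries $t_i$ with orthogonal ranges in a remote tensor factor of $\cO_\infty\cong\bigotimes_{n=1}^\infty\cO_\infty$, and put $v=\sum_ic_i\otimes t_i$. Then $v\lambda_s\in M(C)$ is an approximate isometry that approximately commutes with $C$, and $\gamma_q(v\lambda_s)=e^{iqs}v\lambda_s$. For finitely many $s_j$, we can choose the corresponding $v_j$ with orthogonal ranges. Given a probability measure $\nu=\sum_j\nu_j\delta_{s_j}$, the element $y=\sum_j\nu_j^{1/2}v_j\lambda_{s_j}$ is approximately central and satisfies
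$$y^*\gamma_q(y)\approx\int e^{iqs}d\nu(s)$$
uniformly in $q$.

Letting $\nu$ tend to a Gaussian measure, we obtain a central sequence $y_n\in M(C)$ with $y_n^*\gamma_q(y_n)\to e^{-q^2}$ uniformly on compact sets. This sequence is equicontinuous. Multiplying by an asymptotically invariant approximate unit, we get $y\in F_\gamma(C)$ with $y^*\gamma_q(y)=e^{-q^2}$. The function $e^{-q^2}$ is the coefficient of a cyclic vector $f$ in the regular representation. So $\lambda_qf\mapsto\gamma_q(y)$ extends to the required map $\mathfrak s$.
\end{proof}

We use the following two theorems on separable nuclear $\cO_\infty$-absorbing $C^*$-algebras. By Kirchberg's theorem \cite{G2}, an invertible $KK(X)$-class between two stable such algebras with primitive ideal space $X$ lifts to an isomorphism over $X$. If they absorb $\cO_2$, every homeomorphism of the primitive ideal spaces lifts \cite{G1}. By Szab\'o's theorem \cite[Theorem B]{Sz1}, two Rohlin flows on such an algebra that induce the same action on the primitive ideal space are cocycle conjugate via an approximately inner automorphism.

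\begin{proof}[Proof of Theorem \ref{Oinf}]
Necessity is clear, because a cocycle conjugacy induces a conjugacy of the dual flows. Conversely, Kirchberg's theorem gives an isomorphism
$$\Phi:(A\rtimes_\alpha\R)\otimes\K\to(A'\rtimes_\beta\R)\otimes\K$$
over $X$ with $K_1(\Phi)(\vartheta_\alpha)=\vartheta_\beta$. The flows $\halpha\otimes\id$ and $\hat\beta\otimes\id$ have the Rohlin property by Theorem \ref{dual}. By Szab\'o's theorem, we can make $\Phi$ a cocycle conjugacy between them without changing $K_1(\Phi)$.

By Takai duality and naturality of the Thom isomorphism, we obtain a cocycle conjugacy from $\alpha\otimes\id_\K$ to $\beta\otimes\id_\K$ that sends $[1_A]$ to $[1_{A'}]$ in $K_0$. Since $A'$ is purely infinite and simple, we may compose with an inner automorphism and assume that it sends $1_A\otimes e_{11}$ to $1_{A'}\otimes e_{11}$. Both flows fix this projection, so the cocycle commutes with it. Cutting down gives the result.
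\end{proof}

The same argument, with the $\cO_2$-absorbing form of Kirchberg's theorem, proves Theorem \ref{O2} for unobstructed flows.

\begin{proposition}\label{auto}
Let $A$ be a unital Kirchberg algebra such that $K_1(A)$ is a torsion group and $[1]\in K_0(A)$ has infinite order. Then every flow on $A$ is unobstructed. In particular, Theorem \ref{Oinf} classifies all $\cO_\infty$-stable flows on $\cO_\infty$.
\end{proposition}

\begin{proof}
Let $(p,t)\in\Lambda$ with $p\neq0$ and $t>0$, and let $u$ be a corresponding unitary. Then $pt=2\pi m$ with $m\neq0$. Replacing $(p,t)$ by a multiple, we may assume that there is a path of unitaries $u_r$ from $1$ to $u$. The map $(s,r)\mapsto\alpha_s(u_r)u_r^*$ on $[0,t]\times[0,1]$ shows that the loop $s\mapsto e^{ips}$ is homotopic to the loop $r\mapsto uu_ru^*u_r^*$. The latter is null-homotopic, through $(r',r)\mapsto u_{r'}u_ru_{r'}^*u_r^*$ on the triangle $r\leq r'$. Bott periodicity gives $m[1]=0$, a contradiction.
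\end{proof}

\section{Obstructed flows}\label{secobs}
In this section $\alpha$ and $\beta$ are obstructed and $\Lambda(\alpha)=\Lambda(\beta)=\Lambda$. We fix a basis $\Lambda_0$, and unitaries $u_k\in A$ and $u'_k\in A'$ for $k\in\Lambda_0$. A morphism $(\varphi,w)$ is \textit{marked} if
$$\varphi(u_k)=w_tu'_k,\qquad k=(p,t)\in\Lambda_0.$$
Compositions of marked morphisms are marked. A cocycle conjugacy is marked for a suitable choice of the $u'_k$. A \textit{homotopy} is a family $(\varphi_r,w^r)$, $r\in[0,1]$, of marked morphisms such that $\varphi_r(x)$ is continuous in $r$ and $w^r_t$ is continuous in $(r,t)$.

\begin{theorem}\label{obstructed}
\begin{itemize}
\item[(1)] The flows $\alpha\otimes\id_{\cO_2}$ and $\beta\otimes\id_{\cO_2}$ are cocycle conjugate.
\item[(2)] Assume that $\alpha$ and $\beta$ are $\cO_\infty$-stable. They are cocycle conjugate if and only if, for some choice of the $u_k$ and $u'_k$, there are marked morphisms in both directions whose compositions are homotopic to the identities.
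\end{itemize}
\end{theorem}

Part (1) completes the proof of Theorem \ref{O2}. We first prove a uniqueness result and an existence result.

\begin{lemma}\label{unique}
Any two marked morphisms $(\varphi,w),(\psi,w'):(A,\alpha)\to(A',\beta)$ are approximately unitarily equivalent as morphisms into $(A'\otimes\cO_2,\beta\otimes\id)$.
\end{lemma}

\begin{proof}
Let $(\pi,U)$ be a covariant representation of $(A',\beta)$. The unitaries $y_k=\pi(u'_k)^*U_t$ lie in $N_c$ and satisfy (\ref{y}). Since the morphisms are marked, $\rho_\varphi(z_k)=\rho_\psi(z_k)=1$. By Theorem \ref{ideals}, $\ker\rho_\varphi=\ker\rho_\psi$. So Theorem \ref{HB} applies in both directions.

Consider the bounded sequences in $M_2(A'\otimes\cO_2)$ that asymptotically commute with $\mathrm{diag}(\varphi(x),\psi(x))$ for all $x\in A$, and are asymptotically fixed by $\Ad\mathrm{diag}(w_t,w'_t)\circ\beta_t$, uniformly for $|t|\leq1$. Let $\mathcal C$ be the $C^*$-algebra they form modulo null sequences. Using isometries in $\cO_2$ to turn columns into single elements, we see that $e_{11}$ and $e_{22}$ are subequivalent to each other in $\mathcal C$. Their corners contain unital copies of $\cO_2$. So they are full, properly infinite and trivial in $K_0$, and hence equivalent \cite{Cu}. A partial isometry between them lifts to unitaries satisfying (\ref{aue}).
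\end{proof}

\begin{lemma}\label{exist}
There exists a marked morphism $(A,\alpha)\to(A'\otimes\cO_2,\beta\otimes\id)$.
\end{lemma}

\begin{proof}
Put $C=A'\otimes\cO_2\cong\cO_2$, and write $\beta$ for $\beta\otimes\id$. By \cite{KP} there is a unital embedding $\iota:A\to1\otimes\cO_2$. On the Hilbert $C$-module $L^2(\R)\otimes C$, define a covariant pair by
$$(x\xi)(s)=\iota(\alpha_{-s}(x))\xi(s),\qquad(U_g\xi)(s)=\beta_g(\xi(s-g)).$$
Let $\pi(p,t)f(s)=e^{ips}f(s-t)$ on $L^2(\R)$. For $k=(p,t)\in\Lambda_0$, the operator
$$Z_k\xi=u_k^*(U_t\xi)u'_k$$
is the $C$-linear unitary $\pi(k)\otimes\iota(u_k)^*u'_k$. It commutes with $A$ and with all $U_g$. If $\Lambda$ has rank one, the unitary $Z_{(p,0)}=\pi(p,0)\otimes u'_k$ has the same properties. By the formula defining $Z_k$, any $C$-linear operator with these properties commutes with $Z_k$. In both cases we obtain a lattice $L\subset\R^2$ containing $\Lambda$, and a unitary representation
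$$Z_l=\pi(l)\otimes a_l,\qquad l\in L,\quad a_l\in U(C),$$
that commutes with $A$ and $U$.

The Heisenberg module of a lattice is finitely generated and projective. Equivalently, there are Schwartz functions $f_1,\dots,f_n$ such that $\{\pi(l)f_i\}_{l,i}$ is a Parseval frame of $L^2(\R)$ (\cite{R}, \cite{Lu}). With $\xi_i=f_i\otimes1$ and $C$-valued inner products linear on the right, this gives
$$\xi=\sum_{l,i}Z_l\xi_i\langle Z_l\xi_i\,|\,\xi\rangle,\qquad\xi\in L^2(\R)\otimes C.$$
Let $T=xU_g$, where $x\in A$ is smooth for $\alpha$. Then $T\xi_j$ is a $C$-valued Schwartz function, so the series
$$[T]_{ij}=\sum_{l\in L}\langle Z_l\xi_i\,|\,T\xi_j\rangle$$
converges absolutely and defines $[T]\in M_n(C)$. Since $T$ commutes with $Z$, the frame identity and a change of summation index give
$$[TT']=[T]\beta_g([T']),\qquad[x]^*=[x^*],\qquad[U_g]^*=\beta_g([U_{-g}]).$$
In particular $x\mapsto[x]$ extends to a homomorphism on $A$, since the smooth elements are closed under holomorphic functional calculus. The relation $(U_t\xi_j)u'_k=u_kZ_k\xi_j$ gives $[U_t]u'_k=[u_k]$.

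The projection $e=[1]$ is nonzero. Indeed, inserting a character $\chi\in\hat L$ in the series gives a continuous family of projections over the connected space $\hat L$. Its integral is the nonzero matrix $(\langle\xi_i\,|\,\xi_j\rangle)$. As $C\cong\cO_2$, there is $v\in M_{n,1}(C)$ with $v^*v=1$ and $vv^*=e$. Now
$$\varphi(x)=v^*[x]v,\qquad w_g=v^*[U_g]\beta_g(v)$$
is a marked morphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{obstructed}]
By Elliott intertwining for cocycle morphisms \cite[Section 4]{Sz2}, it suffices to find morphisms in both directions whose compositions are approximately unitarily equivalent to the identities.

Let $\cD$ be $\cO_2$ or $\cO_\infty$. If $\beta$ has the form $\beta_0\otimes\id_\cD$, then $\cD\cong\bigotimes_{n=1}^\infty\cD$ gives equivariant unital homomorphisms $A'\otimes\cD\to A'$ that fix the first tensor factor of $A'$ and converge pointwise to the identity on $A'\otimes1$. So two morphisms into $A'$ that are approximately unitarily equivalent in $A'\otimes\cD$ are already so in $A'$. Part (1) now follows from Lemmas \ref{unique} and \ref{exist}.

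For (2), necessity is clear. For sufficiency we show that the ends of a homotopy $\varphi_r$ are approximately unitarily equivalent in $A'\otimes\cO_\infty$, suppressing cocycles from the notation. We adapt the device of Lin and Phillips \cite{LP} that is also used in \cite{GI}. Take a fine partition $0=r_0<\dots<r_n=1$, and projections in $\cO_\infty$ with
$$p_0+p_1'+p_1+\dots+p_n'+p_n=1,\qquad[p_i]=1,\quad[p_i']=-1.$$
The corners of $\cO_\infty$ given by $p_i'+p_i$ and $p_{i-1}+p_i'$ contain $\cO_2$ unitally. By Lemma \ref{unique}, $\varphi_0\otimes1$ is approximately unitarily equivalent to
$$\varphi_0\otimes p_0+\sum_{i=1}^n\varphi_{r_i}\otimes(p_i'+p_i),$$
and $\varphi_1\otimes1$ is approximately unitarily equivalent to
$$\sum_{i=1}^n\varphi_{r_{i-1}}\otimes(p_{i-1}+p_i')+\varphi_1\otimes p_n.$$
On a given finite subset of $A$, and for the cocycles on $|t|\leq1$, these two morphisms are arbitrarily close if the partition is fine enough.
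\end{proof}

\section{Range of the invariant}\label{range}
If $\alpha$ is unobstructed, then (\ref{z}) and the Dauns--Hofmann theorem show that $\Lambda(\alpha)$ consists of the pairs $(0,t)$ for which $t$ is the eigenvalue of a continuous eigenfunction on $X(\alpha)$. If $\alpha$ is obstructed, $X(\alpha)$ is a point. So the next result determines the range of the invariant in Theorem \ref{O2}.

\begin{proposition}
\begin{itemize}
\item[(1)] Every minimal continuous action of $\R$ on the primitive ideal space of a separable nuclear $C^*$-algebra is $X(\alpha)$ for an unobstructed flow $\alpha$ on $\cO_2$.
\item[(2)] Every nonzero discrete subgroup $\Lambda\subset\R^2$ that satisfies $pt\in2\pi\Z$ and meets both axes only in $0$ is $\Lambda(\alpha)$ for a flow on an irrational rotation algebra.
\end{itemize}
\end{proposition}

\begin{proof}
(1) If the space is a point, take a Rohlin flow on $\cO_2$, which is outer and has a simple crossed product. Otherwise, lift the action to a flow on a separable nuclear $C^*$-algebra by \cite{Pa}. Tensor it with a Rohlin flow on $\cO_2$ and with $\id_{\cO_2}$, which does not change the primitive ideal space. The central eigenvectors approximately implement the dual flow, so the ideals of the crossed product are invariant under it. By (F1) and minimality, the crossed product is simple, and it absorbs $\cO_2$. A bounded perturbation of the generator makes the dual flow fix a nonzero projection. Let $\alpha$ be the restriction to that corner, which is isomorphic to $\cO_2$. By Takai duality $X(\alpha)$ is the given space, and $\alpha$ is unobstructed by Lemma \ref{obs}.

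(2) We use linear flows on rotation algebras, as in \cite{Ka}. Let $\{(p_j,t_j)\}$ be a basis of $\Lambda$. In rank two, $p_2/p_1$ is irrational. In rank one, choose $p_2$ with $p_2/p_1$ transcendental. We have $p_1t_1=2\pi m$ with $m\neq0$, so $\theta=p_2t_1/2\pi=mp_2/p_1$ is irrational. Let $A$ be generated by unitaries with $u_1u_2=e^{2\pi i\theta}u_2u_1$, and put $\alpha_s(u_j)=e^{ip_js}u_j$. Then $\alpha_{t_j}=\Ad u_j$ for each basis element; in rank two this uses $p_1t_2+p_2t_1\in2\pi\Z$.

A unitary implementing some $\alpha_s$ is an eigenvector of the gauge action of the torus, hence a multiple of $u_1^au_2^b$. In rank two, faithfulness of $\alpha$ gives $s=at_1+bt_2$. In rank one, we get $\theta(s/t_1-a)\in\Z$ and $ms/t_1+b\theta\in\Z$. As $\theta$ is transcendental, $b=0$ and $s=at_1$. So $\Lambda(\alpha)=\Lambda$.
\end{proof}

\end{document}
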